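\documentclass{article}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ceil}[1]{\lceil #1\rceil}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\late}{\mathrm{late}}
\newcommand{\miss}{\mathrm{miss}}
\newcommand{\protocol}[1]{\par\medskip\noindent\fbox{\parbox{0.97\linewidth}{#1}}\par\medskip}

\title{Randomized Broadcast in Radio Networks with Collision Detection:\\
The Diameter Plus Its Square Root}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized distributed algorithm that broadcasts a message in an unknown radio network with collision detection in
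\[
D+O\big(\sqrt{D\log n\log\log n}+\log^2 n\big)
\]
rounds, with high probability. The coefficient of the diameter $D$ is exactly one. Broadcasting $k$ messages takes only $O(k\log n)$ further rounds. This improves the $O(D+\log^6 n)$ and $O(D+k\log n+\log^6 n)$ bounds of Ghaffari, Haeupler and Khabbazian. In particular, it attains the optimal order $O(D+k\log n+\log^2 n)$.

\smallskip
When the topology is known, $D+O(\log^2 n)$ rounds suffice for one message. We show that collision detection cannot substitute for this knowledge. For $\log^3 n\le D\le n^{\varepsilon}$, broadcasting an atomic or sufficiently long message takes $D+\Omega(\sqrt{D\log n})$ rounds, even with spontaneous transmissions and unbounded packets. The excess over $D$ is thus determined up to a factor $O(\sqrt{\log\log n})$ for all $D\le n^{\varepsilon}$.
\end{abstract}

\section{Introduction}

In the broadcast problem, one node of a radio network has a message that all other nodes must learn. Without interference, flooding would finish in $D$ rounds, where $D$ is the diameter. In a radio network simultaneous transmissions collide, and the basic question is how much time these collisions add.

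Ghaffari, Haeupler and Khabbazian~\cite{GHK} showed that if nodes can detect collisions, then $O(D+\log^6 n)$ rounds suffice without any knowledge of the topology. Their algorithm first builds a communication structure and then uses it, and it loses a constant factor on $D$. With known topology there is no such loss, as $D+O(\log^2 n)$ rounds suffice~\cite{GPX}. The best one could hope for is the same bound for unknown topology.

We show that the constant factor can be removed, for one message and for many, but that $D+\mathrm{polylog}\,n$ is impossible. The price of not knowing the network is an additive term of about $\sqrt{D\log n}$.

\subsection{Model and Problem Statements}

We use the model of~\cite{GHK}. The network is a connected undirected graph with $n$ nodes and diameter $D$. Time is divided into synchronous rounds, and all nodes start in round $1$. In a round, a node either listens or transmits a packet of $B$ bits. A listener with exactly one transmitting neighbor receives that packet. Any other listener learns only whether there was silence or a collision.

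Nodes have distinct ids of $O(\log n)$ bits and know a bound $N$ with $n\le N\le n^{O(1)}$. They know nothing else about the graph, and our algorithm needs no estimate of $D$. A packet can hold a constant number of ids; we use that it holds one id and that $B\ge 2\ceil{\log N}$. Logarithms are to base two, $[m]=\{1,\dots,m\}$, and $n$ is assumed to be sufficiently large.

In \emph{$k$-message broadcast}, a source holds $k$ messages of $O(B)$ bits each, where $k$ is known, and every node must learn all of them. \emph{Single-message broadcast} is the case $k=1$. ``With high probability'' (w.h.p.) means with probability at least $1-n^{-\gamma}$ for an arbitrary fixed $\gamma\ge1$.

For the lower bound, say that the source is \emph{reached} at time $0$. Any other node is reached in the first round in which it receives a packet, of any content, from a node reached earlier. A message is \emph{atomic} if it can travel only inside packets, so that only reached nodes can know it.

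\subsection{Our Results}

We prove the following three theorems.

\begin{theorem}\label{thm:single}
With collision detection and unknown topology, single-message broadcast can be solved w.h.p.\ in $D+O(\sqrt{D\log n\log\log n}+\log^2 n)$ rounds.
\end{theorem}

\begin{theorem}\label{thm:multi}
With collision detection and unknown topology, $k$-message broadcast can be solved w.h.p.\ in $D+O(\sqrt{D\log n\log\log n}+k\log n+\log^2 n)$ rounds.
\end{theorem}

\begin{theorem}\label{thm:lower}
There is a constant $\varepsilon>0$ such that the following holds for $\log^3 n\le D\le n^{\varepsilon}$. Consider any randomized algorithm with collision detection, unbounded packets, and knowledge of $n$ and $D$. On some $n$-node network of diameter $D$, with probability $1-o(1)$, some node is not reached within $D+\varepsilon\sqrt{D\log n}$ rounds. Consequently, broadcast takes $D+\Omega(\sqrt{D\log n})$ rounds if the message is atomic or has at least $2n^2$ bits.
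\end{theorem}

The bound of Theorem~\ref{thm:multi} is at most $(1+o(1))D+O(k\log n+\log^2 n)$. There are networks of radius two that require $\Omega(\log^2 n)$ rounds~\cite{ABLP} and $\Omega(k\log n)$ rounds~\cite{AGHK}, even with known topology. Putting a path in front of the source gives the lower bound $D+\Omega(k\log n+\log^2 n)$, say for $4\le D\le n/2$. So our running time has the optimal order. For $D\le (k+\log n)^2\log n/\log\log n$, even its excess over $D$ has the optimal order.

For larger $D$, up to $n^\varepsilon$, Theorem~\ref{thm:lower} shows that the excess is optimal up to a factor $O(\sqrt{\log\log n})$. We do not know how to close this gap. Some condition on the message is needed in Theorem~\ref{thm:lower}, as it is in the $\Omega(\log^2 n)$ bound, because a $B$-bit message can be spelled out with collisions in $D+O(B)$ rounds~\cite{GH,CDbeep}. Our upper bounds hold uniformly in $B$.

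\smallskip
The proofs have three main ingredients.
\begin{enumerate}
\item[\textbf{(A)}] A \emph{backbone hierarchy}, which replaces the gathering spanning trees of~\cite{GPX,GHK}. For $w$ consecutive BFS levels it is built in time $O(w+\log^2 n)$, compared with $O(w\log^4 n)$ in~\cite{GHK}. It also has only polylogarithmic contention where contention matters. A message therefore typically crosses the $w$ levels with a delay of only $O(\log n\log\log n)$.
\item[\textbf{(B)}] A way of running both the construction and the broadcast just behind the BFS wave. Constant factors then multiply only the delay behind the wave, and not $D$.
\item[\textbf{(C)}] A family of networks in which the shortest route depends on edges that no preprocessing can discover in time. It combines collision gadgets with graphs from lower bounds for additive spanners.
\end{enumerate}

\subsection{Related Work}

\paragraph{Single-Message Broadcast:}
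Without collision detection, the Decay protocol~\cite{BGI} takes $O(D\log n+\log^2 n)$ rounds. This was improved to $O(D\log\frac nD+\log^2 n)$~\cite{CR,KP}, which is optimal if uninformed nodes must stay silent~\cite{ABLP,KM}. Spontaneous transmissions help~\cite{HW} and allow $O(D\log n/\log D+\mathrm{polylog}\,n)$ rounds~\cite{CD}. With collision detection, the closest work is the $O(D+\log^6 n)$ algorithm of~\cite{GHK}. A bound of $O(D+\log^2 n)$ is claimed in the preprint~\cite{AR}, which we do not use. Neither has coefficient one on $D$.

For known topology, Elkin and Kortsarz~\cite{EK} obtained $D+O(\sqrt D\log^2 n)$. G\k{a}sieniec, Peleg and Xin~\cite{GPX} then removed the square root. Theorem~\ref{thm:lower} says that this second step has no counterpart for unknown topology.

\paragraph{Multi-Message Broadcast:}
The bounds of~\cite{GHK} are $O(D+k\log n+\log^2 n)$ for known topology and $O(D+k\log n+\log^6 n)$ for unknown topology with collision detection. We know of no later improvement of the second bound. Like~\cite{GHK}, we use random linear network coding~\cite{Ho} and Haeupler's projection analysis~\cite{Hae}.

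\paragraph{Techniques:}
The division into collision-free fast paths and slow edges comes from~\cite{GPX}. From~\cite{GHK} we take the decomposition into rings, the scheduling of slow transmissions by a virtual distance modulo three, and the analysis backwards in time. Spacing waves three rounds apart is the idea behind beep waves~\cite{GH,CDbeep}, and merging by coin flips is the standard random-mate technique. The geometry of our lower bound, with alternating convex directions and one layered graph nested in another, follows Hesse~\cite{Hesse}, Abboud and Bodwin~\cite{AB}, and Abboud, Bodwin and Pettie~\cite{ABP}.

\section{Backbone Hierarchies}\label{sec:hier}

Section~\ref{sec:tools} presents two tools. Section~\ref{sec:def} defines backbone hierarchies, and Section~\ref{sec:constr} constructs them. In this section and the next,
\[
\lambda=\ceil{\log N},\qquad J=\ceil{\log\lambda},\qquad Q=64J,\qquad W=\ceil{C\lambda/J},
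\]
where $C$ is a large constant depending on $\gamma$. Note that $\lambda^{-W}\le 2^{-C\lambda/2}$.

\subsection{Black-Box Tools}\label{sec:tools}

The \emph{level} of a node is its distance from the source. Its \emph{parents} and \emph{children} are its neighbors on the previous and the next level. We describe the algorithm in \emph{steps} rather than rounds.

\protocol{\textbf{A Step:} Each node may send one packet \emph{down} and one packet \emph{up}. It observes two separate channels, both with collision detection. One carries what its parents send down, and the other carries what its children send up. A node observes the first channel \emph{before} deciding what to send down in the same step.}

Thus a packet can descend through any number of levels in one step. Also, each pair of consecutive levels has its own channels. To \emph{beep} is to send an arbitrary packet, and a node \emph{hears a beep} if the channel is not silent.

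\begin{lemma}\label{lem:steps}
An algorithm of $T$ steps, in which nodes know their levels, can be run in $D+6T+2$ rounds.
\end{lemma}
\begin{proof}
The source transmits in round $1$. Any other node waits for the first round $\ell$ in which it observes a packet or a collision, takes $\ell$ as its level, and transmits in round $\ell+1$. By induction these levels are correct.

For step $j\ge1$, a node of level $\ell$ transmits its down packet in round $\ell+6j-2$ and its up packet in round $\ell+6j+1$. Level $\ell$ transmits only in rounds congruent to $\ell+1$ modulo $3$, so at most one of any three consecutive levels transmits in a round. The node therefore observes exactly its parents' down packets in round $\ell+6j-3$, and exactly its children's up packets in round $\ell+6j+2$.
\end{proof}

A \emph{Decay phase of order $m$}~\cite{BGI} has steps $j=0,\dots,m$. In step $j$, each participant sends independently with probability $2^{-j}$.

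\begin{lemma}[\cite{BGI}]\label{lem:decay}
Fix a set of $x$ participants, where $1\le x\le 2^m$. In step $\ceil{\log x}$, exactly one of them sends with probability at least $1/8$.
\end{lemma}

Indeed, this probability is $xp(1-p)^{x-1}\ge\frac1{2e}$, where $\frac1{2x}<p\le\frac1x$.

\subsection{The Definition}\label{sec:def}

A \emph{ring} of width $w=b-a$ consists of the levels $a,\dots,b$, some of which may be empty, and the edges between consecutive ones. Its \emph{top nodes} are those of level $a$, and the others are its \emph{inner nodes}. When we discuss a ring, adjacency and communication refer only to its edges.

A \emph{fast path} is a path with at least one edge in which each node is a parent of the next. A family of fast paths is \emph{collision-free} if the paths are vertex-disjoint and, for every edge $(u,v)$ of the family, $u$ is the only parent of $v$ that is the upper end of an edge of the family. Suppose that some first nodes of the paths send down, and that the intermediate nodes forward what they hear. Then in a single step each of these packets reaches all nodes of its path.

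\begin{definition}\label{def:hier}
A \emph{backbone hierarchy} of a ring consists of the following, for each $e\in[W]$: node sets $A_e\subseteq X_e$, and collision-free families $\cF_{e,1},\dots,\cF_{e,Q}$ whose paths start in $X_e$. The set $A_1$ is the set of inner nodes, and we put $A_{W+1}=\emptyset$. Let $Y_e$ consist of the top nodes, the nodes of $A_e$, and the neighbors of $A_e$.

The \emph{virtual graph} on $X_e$ contains every ring edge inside $X_e$, in both directions. It also contains an arc from the first node of each path in each $\cF_{e,q}$ to every other node of that path that lies in $X_e$. Let $d_e(v)$ be the distance from $X_e\cap Y_{e+1}$ to $v$ in this graph. We require:
\begin{enumerate}
\item[\textup{(H1)}] $d_e(v)\le 3Q$ for every $v\in X_e$.
\item[\textup{(H2)}] Every node outside $Y_{e+1}$ has at most $\lambda^4$ neighbors in $X_e$.
\end{enumerate}
\end{definition}

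The set $Y_1$ is the whole ring, and $Y_{W+1}$ is its top level. The backbone $X_e$ will carry messages from $Y_{e+1}$ to $Y_e$. In a distributed construction, each node must learn which sets $X_e$ contain it and its labels $d_e$. For each family, it must also learn whether it is the upper end of an edge and whether it is the lower end of one.

\subsection{Distributed Construction}\label{sec:constr}

\begin{theorem}\label{thm:constr}
A backbone hierarchy of a ring of width $w$ can be constructed w.h.p.\ in $3w+O(\lambda^2)$ steps.
\end{theorem}

First, all nodes send their ids down in $O(\lambda)$ Decay phases of order $\lambda$. By Lemma~\ref{lem:decay}, w.h.p.\ every inner node $v$ learns the id of some parent $p(v)$. We assume from now on that this has happened.

\subsubsection{The Merging Phase}

The input of a phase is a set $T$ of inner nodes, each holding a \emph{token}. Tokens climb until they obstruct each other. A constant fraction of the obstructed tokens is then discarded.

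\protocol{\textbf{Merging Phase:} For $\ell=b,b-1,\dots,a+1$, levels $\ell-1$ and $\ell$ do the following. Let $M_\ell$ be the set of nodes of level $\ell$ that are in $T$ or have been handed a token in this phase. Two tokens at one node count as one.

\smallskip
\textbf{Stage I} (three steps). The nodes of $M_\ell$ beep up. Each node of level $\ell-1$ that observed a collision beeps down, and the nodes of $M_\ell$ that hear this beep are \emph{stopped}. Each other $v\in M_\ell$ hands its token to $p(v)$ by sending the id of $p(v)$ up. The edge $(p(v),v)$ joins the family $\cF$.

\smallskip
\textbf{Stage II.} Each stopped node flips a fair coin to become a \emph{head} or a \emph{tail}. The heads beep up. The nodes that hear this beep run a downward Decay phase of order $\lambda$, with an acknowledgment step after each of its steps. When a tail receives its first packet of this Decay phase, it beeps up in the acknowledgment step and discards its token. A node that hears an acknowledgment directly after sending becomes a \emph{relay}.}

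The output $T'$ is the set of stopped nodes that keep their tokens. We view $\cF$ as the family of its maximal paths. Let $Z$ consist of the stopped nodes, the relays, and the top nodes that were handed a token.

\begin{lemma}\label{lem:merge}
A merging phase has the following properties.
\begin{enumerate}
\item[(a)] The family $\cF$ is collision-free. Each of its paths starts at a stopped node or at a top node in $Z$. Each node of $T$ is stopped or lies on one of these paths.
\item[(b)] Each relay is adjacent to a node of $T'$. Each stopped node outside $T'$ is adjacent to a relay.
\item[(c)] $|Z|\le 2|T|$ and $\E|T'|\le\frac{31}{32}|T|$.
\end{enumerate}
\end{lemma}
\begin{proof}
A node of $M_\ell$ is stopped exactly when it shares a parent with another node of $M_\ell$. In that case both are stopped.

(a) Suppose $v\in M_\ell$ is not stopped. Then no parent of $v$ has another child in $M_\ell$. So $p(v)$ receives the packet of $v$, and $p(v')$ is not a parent of $v$ for any other $v'\in M_\ell$. This gives both vertex-disjointness and collision-freeness. The first node of a maximal path was handed a token and did not pass it on, so it is stopped or a top node. A node of $T$ that is not stopped is the lower end of an edge of $\cF$.

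(b) A relay heard the beep of a head, and heads keep their tokens. When a tail discards its token, the parent from which it received a packet becomes a relay.

(c) Tokens are never duplicated, so at most $|T|$ nodes are stopped or are top nodes holding a token. A tail acknowledges at most once, and exactly one of its parents has just sent when it does so. Hence there are at most $|T|$ relays.

Now let $v$ be stopped, and let $v'$ be another stopped node that shares a parent with $v$. With probability $1/4$, node $v$ is a tail and $v'$ is a head. Then a parent of $v$ takes part in the Decay phase, and $v$ discards its token with probability at least $1/8$.
\end{proof}

\subsubsection{From Phases to a Hierarchy}

\protocol{\textbf{Epoch $e$}, for $e=1,\dots,W$: Let $T_1$ be the set of inner nodes in $A_e$. For $q=1,\dots,Q$, run a merging phase on $T_q$. Call its output $T_{q+1}$, its family $\cF_{e,q}$, and its set $Z_q$. Put $X_e=A_e\cup Z_1\cup\dots\cup Z_Q$. Sample each node of $X_e$ independently with probability $\lambda^{-2}$. Let $A_{e+1}$ consist of $T_{Q+1}$ and the sampled nodes.}

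The sampling is what limits contention. A node with many neighbors in $X_e$ acquires a neighbor in $A_{e+1}$, and then it does not need to hear from $X_e$ at all.

\begin{lemma}\label{lem:epochs}
W.h.p., the epochs produce a backbone hierarchy.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:merge}(c), $|X_e|\le(2Q+1)|A_e|$. Since $(31/32)^Q\le\lambda^{-2}$,
\[
\E\big[\,|A_{e+1}|\ \big|\ A_e\big]\le (2Q+2)\lambda^{-2}|A_e|\le |A_e|/\lambda .
\]
So $\E|A_{W+1}|\le n\lambda^{-W}$, and w.h.p.\ $A_{W+1}=\emptyset$.

For (H1), note that every $T_q$ is contained in $X_e$. The nodes of $T_{Q+1}$ and the top nodes in $X_e$ have $d_e=0$. Suppose that $d_e\le d$ on $T_{q+1}$. By Lemma~\ref{lem:merge}(b), the relays of phase $q$ have $d_e\le d+1$, and its stopped nodes have $d_e\le d+2$. By Lemma~\ref{lem:merge}(a), $d_e\le d+3$ on $T_q$. Downward induction on $q$ covers all of $X_e$ and gives (H1).

For (H2), condition on $X_e$. If a node has more than $\lambda^4$ neighbors in $X_e$, the probability that none is sampled is at most $\exp(-\lambda^2)$. Take a union bound over the nodes and the epochs.
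\end{proof}

\subsubsection{Pipelining the Construction}

\begin{proof}[Proof of Theorem~\ref{thm:constr}]
Number the phases of all epochs consecutively by $i=0,\dots,WQ-1$. A phase occupies a pair of levels for $\Lambda=2\lambda+6$ steps. Let the pair $(\ell-1,\ell)$ begin phase $i$ at time $3(b-\ell)+i\Lambda$ after the choice of parents.

At that time the pair $(\ell,\ell+1)$ has just completed Stage~I of phase $i$, and both pairs have completed all earlier phases. So each node of level $\ell$ has been able to do any sampling that is due, and it knows whether it belongs to $M_\ell$. The nodes of level $\ell-1$ only react to what they hear from level $\ell$. The timing is therefore valid, and all epochs end within $3w+WQ\Lambda=3w+O(\lambda^2)$ steps.

It remains to compute the labels. We do this for one $e$ after another, by breadth-first search in the virtual graph. In one step the nodes of $A_{e+1}$ beep in both directions, which identifies $Y_{e+1}$ and hence the nodes of label $0$. For $d=0,\dots,3Q-1$ we then use $Q+1$ steps. In the first, the nodes of label $d$ beep in both directions. In the others, one for each family $\cF_{e,q}$, the first nodes that have label $d$ send a beep down their paths. Each unlabeled node of $X_e$ that gets a beep in the first step, or along its own path in another step, takes label $d+1$. This takes $O(WQ^2)=O(\lambda J)$ steps in total.
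\end{proof}

\section{Single-Message and Multi-Message Broadcast}

This section proves Theorem~\ref{thm:multi}. Theorem~\ref{thm:single} is the case $k=1$.

\subsection{Challenges in Keeping Up with the Wave}

By Lemma~\ref{lem:steps}, we only have to count steps. Rings of width $w$ are built in parallel in $O(w+\lambda^2)$ steps. If crossing a ring takes $P$ steps, the broadcast then takes about $PD/w$ steps, and the two costs balance at $\sqrt{DP}$.

Two difficulties remain. First, crossing a ring with high probability can take $\Omega(\lambda^2)$ steps~\cite{ABLP}, which is too slow. We use a schedule of period $P=O(\lambda J)$ that may fail for a given node with probability $O(1/\lambda)$, and we amortize the failures over the rings. Second, a packet may have room for only $O(\lambda)$ coding coefficients. So messages are coded in small generations, and the generations must follow each other closely without waiting at ring boundaries.

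\subsection{A Transmission Schedule Atop a Backbone Hierarchy}

\subsubsection{The Schedule}

Fix a ring and a backbone hierarchy. A packet is \emph{fresh} when it is created, as opposed to forwarded. The contents of fresh packets are specified in Section~\ref{sec:coding}. Nodes send when scheduled even if they have nothing useful to send.

\protocol{\textbf{Schedule:} A \emph{period} consists of the blocks $e=W,W-1,\dots,1$, in this order. Block $e$ consists of $32(3Q+1)$ \emph{cycles}, and each cycle has two parts.

\smallskip
(a) \emph{Fast steps.} For each $q\in[Q]$ there is one step in which the first node of each path of $\cF_{e,q}$ sends a fresh packet down its path.

\smallskip
(b) \emph{Slow steps.} For each $r\in\{0,1,2\}$, the nodes $u\in X_e$ with $d_e(u)\equiv r\pmod 3$ run a Decay phase of order $4J$. They send fresh packets, in both directions.}

A period has $P=\Theta(WJ^2)=\Theta(\lambda J)$ steps.

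\subsubsection{The Analysis}

Mark each fresh packet \emph{open} independently with probability $1/2$. An \emph{open route} from $u$ to $v$ is a sequence $u=u_0,\dots,u_m=v$, with $m\ge0$, such that each $u_{j+1}$ receives an open packet created by $u_j$, and these receptions occur in strictly increasing steps. The receptions and marks of different cycles are independent. We may therefore reveal them backwards in time.

\begin{lemma}\label{lem:cross}
Fix an inner node $v$ and a period. With probability at least $1-\frac1{2\lambda}$, the period contains an open route from a top node to $v$.
\end{lemma}
\begin{proof}
Consider block $e$, and put $d_e(x)=3Q+1$ for $x\notin X_e$. Let $x\in(X_e\cup Y_e)\setminus Y_{e+1}$. We claim that in each cycle, with probability at least $1/16$, node $x$ receives an open packet created by a node of $X_e$ with a smaller label. By (H2), $x$ has at most $2^{4J}$ neighbors in $X_e$, so Lemma~\ref{lem:decay} applies to them. There are three cases.

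\smallskip
\textbf{Case (A):} $x\notin X_e$. The node $x$ lies in $Y_e$ and is not a top node, so it has a neighbor in $A_e\subseteq X_e$. In the Decay phase of that neighbor, $x$ receives an open packet with probability at least $1/16$. By (H1), the sender has a smaller label.

\smallskip
\textbf{Case (B):} $x\in X_e$, and $x$ has a neighbor in $X_e$ of label $d_e(x)-1$. The labels of all its neighbors in $X_e$ are within one of $d_e(x)$. So in the Decay phase for the residue of $d_e(x)-1$, all participating neighbors have label $d_e(x)-1$. Again the probability is at least $1/16$.

\smallskip
\textbf{Case (C):} Otherwise, since $d_e(x)\ge1$, node $x$ lies on a fast path whose first node has label $d_e(x)-1$. It receives the packet of that node, which is open with probability $1/2$.

\smallskip
Start at any node of $Y_e$ and go through the cycles of block $e$ from last to first. Move to the creator of such a packet whenever there is one, and stop on entering $Y_{e+1}$. At most $3Q+1$ moves are needed. By a Chernoff bound, the $32(3Q+1)$ cycles fail to supply them with probability at most $\exp(-(3Q+1)/4)\le\lambda^{-48}$.

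Now start at $v\in Y_1$ and apply this to the blocks $1,2,\dots,W$, which is backwards in time. We arrive in $Y_{W+1}$, the top level, except with probability $W\lambda^{-48}\le\frac1{2\lambda}$.
\end{proof}

\subsection{Combining the Rings with Network Coding}\label{sec:coding}

For $\rho\ge1$, ring $\rho$ consists of the levels from $P\rho(\rho-1)/2$ to $P\rho(\rho+1)/2$, so it has width $\rho P$. The only top node of ring $1$ is the source, and the top nodes of ring $\rho+1$ are inner nodes of ring $\rho$. Each pair of consecutive levels belongs to one ring, so different rings never interfere. The number of rings that have an inner node is $R\le 1+\sqrt{2D/P}$.

A \emph{generation} consists of $\lambda$ strings of $B-\lambda$ bits. A packet of that generation holds a coefficient vector in $\mathbb F_2^\lambda$ and the corresponding linear combination of the strings. The $k$ messages fill $K=O(1+k/\lambda)$ generations. Fix a binary linear code of dimension $K$, length $K'=O(K)$ and distance greater than $K'/4$, which exists by the Gilbert--Varshamov bound. The source applies this code to each bit position. It obtains $K'$ generations, any three quarters of which determine the messages.

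Divide time into periods of $P$ steps. By Theorem~\ref{thm:constr}, there is a $\pi_0=O(\lambda^2/P)$ such that the construction in ring $\rho$ ends before period $\pi_0+3\rho$.

\protocol{\textbf{Broadcast Algorithm:} All rings start to construct their hierarchies in step $1$. For $g=0,\dots,K'-1$, ring $\rho$ runs the schedule for generation $g$ in the $W$ periods starting with period $\pi_0+3\rho+gW$. A fresh packet is a uniformly random element of the span of the packets of that generation that its creator received in earlier steps. The source starts with the full span.}

W.h.p.\ all constructions succeed. We condition on this and fix the hierarchies.

\begin{lemma}\label{lem:route}
Fix a node $v$ and a generation $g$. With probability at least $1-2n\lambda^{-W}$, there is an open route from the source to $v$ that uses only packets of generation $g$.
\end{lemma}
\begin{proof}
We may assume that $v$ is not the source. We build the route backwards, keeping a ring $\rho$, an inner node $u$ of that ring, and a counter $z$. Initially $u=v$ and $z=0$. An \emph{attempt} looks for an open route from a top node of ring $\rho$ to $u$ in period
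\[
\pi_0+3\rho+gW+(W-1-z).
\]
On success, we replace $u$ by that top node, $\rho$ by $\rho-1$, and $z$ by $\max\{z-1,0\}$. On failure, we increase $z$ by one. We stop when $\rho=0$ or $z=W$.

Every attempt uses a period that its ring devotes to generation $g$, and this period is strictly earlier than that of the previous attempt. Hence, if we stop with $\rho=0$, the pieces form the required route. Also, by Lemma~\ref{lem:cross}, each attempt fails with probability at most $\frac1{2\lambda}$ conditioned on all previous attempts.

Suppose we stop with $z=W$, and consider the last attempt made with $z=0$. It is the first attempt in its ring. From then on, each success lowers $z$ by exactly one. So for some $j\ge0$, the $W+2j$ attempts starting with this one include $W+j$ failures. Summing over the ring, over $j$, and over the positions of the failures, the probability of this is at most
\[
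R\sum_{j\ge0}2^{W+2j}(2\lambda)^{-W-j}\le 2n\lambda^{-W}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:multi}]
Fix a generation and a nonzero $\mu\in\mathbb F_2^\lambda$. Following~\cite{Hae}, say that a node \emph{knows} $\mu$ if its span contains a coefficient vector $c$ with $\langle\mu,c\rangle=1$. If the creator of a fresh packet knows $\mu$, then the coefficient vector of that packet has inner product $1$ with $\mu$ with probability exactly $1/2$, whatever happened before. Mark the packet open in this event. Mark all other fresh packets by independent fair coins.

These marks are independent fair bits, and they are independent of who sends in which step. So Lemma~\ref{lem:route} applies to them. Along an open route from the source, each node in turn comes to know $\mu$.

A node that knows every nonzero $\mu$ has the full span and can decode the generation. Thus a given node misses a given generation with probability at most $2^\lambda\cdot2n\lambda^{-W}\le n^{-\gamma-2}$, for large $C$. By Markov's inequality, it misses more than a quarter of the generations with probability at most $4n^{-\gamma-2}$. Hence w.h.p.\ all nodes recover all messages.

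The number of steps is
\[
O\big((\pi_0+3R+K'W)P\big)=O\big(\lambda^2+\sqrt{DP}+K'\lambda^2\big)
=O\big(\sqrt{D\lambda J}+k\lambda+\lambda^2\big).
\]
Lemma~\ref{lem:steps} completes the proof.
\end{proof}

\section{The Lower Bound}

This section proves Theorem~\ref{thm:lower}. Its notation is independent of the previous two sections.

\subsection{Challenges in Hiding a Route}

Suppose the message comes to a branching where not all branches can be served at once. Suppose also that only one branch is short, and that this becomes visible only $X$ hops later. An algorithm that is fewer than $X$ rounds behind has to guess. If a guess typically costs $\Omega(\log n)$ rounds, then $D/X$ branchings force a delay of order $\min\{X,(D/X)\log n\}$. This suggests $X\approx\sqrt{D\log n}$.

The obstacle is that nodes may transmit spontaneously. Distant nodes have a long time to explore their surroundings and find the short branches. We therefore overlay many routes, so densely that very little can be learned about a typical one, and attach the source to a random route.

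\subsection{The Network}

Let $\delta>0$ be a sufficiently small constant, let $\log^3 n\le D\le n^\delta$, and set
\begin{gather*}
q=\lfloor\delta\log n\rfloor,\qquad X=2\big\lfloor\sqrt{Dq}/40\big\rfloor,\qquad h=2\ceil{40X/q},\\
S=2X+q^2+4q,\qquad D_0=hS,\qquad \Delta=(3^qD)^2 .
\end{gather*}
Since $D\ge q^3/\delta^3$, we have $X\ge q^2$. Hence $S\le4X$ and $h\le82X/q$, which gives $D_0+2X\le 330X^2/q\le D$.

For integers $r$ and $c$, let $\phi_r(c)=(c,c^2,0,0)$ if $r$ is even, and $\phi_r(c)=(0,0,c,c^2)$ if $r$ is odd.

\begin{lemma}\label{lem:convex}
Let $r$ range over at most $D$ integers, and let $c_r,c'_r\in[M]$, where $c_r$ depends only on the parity of $r$. If $\sum_r\phi_r(c'_r)\equiv\sum_r\phi_r(c_r)\pmod{2DM^2}$, then $c'_r=c_r$ for all $r$.
\end{lemma}
\begin{proof}
All coordinates lie in $[0,DM^2]$, so the two sums are equal. Fix a parity, and let $a$ be the common value of the $c_r$ of that parity. On these indices, the $c'_r$ have the same sum and the same sum of squares as the $c_r$. So $\sum(c'_r-a)^2=\sum(c_r-a)^2=0$.
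\end{proof}

Let $\cY=(\mathbb Z_{2D\Delta^2})^4$, and number its elements by a bijection $y\mapsto\bar y\in[|\cY|]$. Let $\cZ=(\mathbb Z_{2D|\cY|^2})^4$.

\paragraph{Splitters:}
A \emph{fork} has a root, two middle nodes adjacent to the root, and three outputs. Outputs $1$ and $2$ are adjacent to the first and the second middle node, respectively, and output $3$ is adjacent to both. A \emph{splitter} is a complete ternary tree of forks with $q$ tiers, in which the outputs of one tier are the roots of the next. Its leaves are at distance $2q$ from its root and are indexed by the words $w\in[3]^q$.

\paragraph{Mergers:}
A \emph{merger} of sign $\chi\in\{\pm1\}$ has a \emph{wire} for every tier $r\in\{0,\dots,q\}$, start position $y\in\cY$, direction $c\in[\Delta]$ and word $w\in[3]^{q-r}$. The wire is a path with $q$ edges, and its end position is $y+\chi\phi_r(c)$. Wires are connected as follows.
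\begin{itemize}
\item The tier-$0$ wires with start position $y$ and word $w$ share their first node, called \emph{input} $(y,w)$. The tier-$q$ wires with end position $y$ share their last node, called \emph{exit} $y$.
\item For $r\in[q]$, $y\in\cY$ and $w\in[3]^{q-r}$ there is a \emph{junction} $(r,y,w)$. Its in-port $(c,j)\in[\Delta]\times[3]$ is the last node of the wire of tier $r-1$ with end position $y$, direction $c$ and word $wj$. Its out-port $c'\in[\Delta]$ is the first node of the wire of tier $r$ with start position $y$, direction $c'$ and word $w$.
\item A junction has a \emph{switch} $\sigma\in[3]$ for each pair $(c,c')\in[\Delta]^2$. This switch contributes one edge, from in-port $(c,\sigma)$ to out-port $c'$.
\end{itemize}

\paragraph{The Core:}
There is a \emph{terminal} $(i,z,y)$ for every $i\in[h+1]$, $z\in\cZ$ and $y\in\cY$. Stage $i\in[h]$ has a merger $(i,z)$ of sign $(-1)^i$ for every $z\in\cZ$, whose exit $y$ is the terminal $(i+1,z,y)$. Stage $i$ also has a splitter rooted at each terminal $(i,z,y)$. Leaf $w$ of this splitter is joined to input $(y,w)$ of merger $(i,z+\phi_i(\bar y))$ by a \emph{cable}, which is a path with $2X$ edges.

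The core is layered. Its nodes have depths $0,\dots,D_0$, each edge joins consecutive depths, and terminal $(i,z,y)$ has depth $(i-1)S$. The merger inputs of stage $i$ have depth $t_i=(i-1)S+2q+2X$.

\paragraph{Lines:}
A \emph{line} is a tuple $\cL=(z_1,y_1,a,b)\in\cZ\times\cY\times[\Delta]^2$. Put $c_r=a$ for even $r$ and $c_r=b$ for odd $r$, and define
\[
y_{i+1}=y_i+(-1)^i\sum_{r=0}^q\phi_r(c_r),\qquad z_{i+1}=z_i+\phi_i(\bar y_i),\qquad x_i=(i,z_i,y_i).
\]
Note that $y_i$ depends only on the parity of $i$. For each $r\in[q]$ and $w\in[3]^{q-r}$, the line \emph{owns} the switch $(c_{r-1},c_r)$ of the junction
\[
\Big(r,\ y_i+(-1)^i\sum_{r'<r}\phi_{r'}(c_{r'}),\ w\Big)
\]
in merger $(i,z_{i+1})$. We write $\sigma_{\cL,i}(w)$ for this switch. A line owns $(3^q-1)/2$ switches in each stage. Every switch is owned by exactly one line: its location determines $a$ and $b$, then $y_i$ and $z_{i+1}$, and then $y_1$ and $z_1$.

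For $w\in[3]^q$, let $\miss_i(w)$ be the number of $j\in[q]$ with $w_j\ne\sigma_{\cL,i}(w_1\cdots w_{j-1})$. Exactly one word has $\miss_i(w)=0$. Following this word and the directions $c_r$ gives a path of length $S$ from $x_i$ to $x_{i+1}$.

\protocol{\textbf{The Random Network:} Choose the line $\cL$ and all switches independently and uniformly. Add a \emph{hub}, and join it to each core node by a separate path with $(D_0+X)/2$ edges. Join the source $s$ to $x_1$ by a path with $X$ edges. Join $x_{h+1}$ to a target $t$ by a path with $D-D_0-X\ge X$ edges. Call these two paths the \emph{tails}. Attach leaves to the hub until there are $n$ nodes.}

Before the leaves are added, the number of nodes is $(3^qD)^{O(1)}$, which is at most $n$ for small $\delta$. The node set and the ids are fixed in advance. The line affects only the two edges that attach the tails to the core.

The diameter is exactly $D$. Indeed, all nodes outside the tails are within $(D_0+X)/2$ of the hub, so two nodes are at distance at most $D$ unless they lie on different tails. The distance from $x_1$ to $x_{h+1}$ is $D_0$. So nodes on different tails are also at distance at most $D$, with equality for $s$ and $t$.

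\subsection{The Analysis}

Fix the message and the coins of the algorithm. Let $\tau(v)$ be the time at which $v$ is reached. Consider a fork with root $x$ in the splitter of $x_i$. Call one of its outputs \emph{prompt} if $\tau(x)+2\le t_i$ and, in round $\tau(x)+2$, that output receives a packet from a middle node of the fork. If outputs $1$ and $2$ are prompt, then both middle nodes transmit in that round. So each fork has at most two prompt outputs.

Let $\late_i(w)$ be the number of outputs that are not prompt among the $q$ outputs leading to leaf $w$. Induction on the tiers gives
\begin{equation}\label{eq:late}
\sum_{w\in[3]^q}8^{-\late_i(w)}\le(17/8)^q .
\end{equation}
Stage $i$ is \emph{cheap} if $\late_i(w)+\miss_i(w)\le q/20$ for some $w$, and \emph{expensive} otherwise.

\begin{lemma}\label{lem:lag}
If at least $h/4$ stages are expensive, then $\tau(t)\ge D+X$.
\end{lemma}
\begin{proof}
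Suppose that $\tau(t)<D+X$. Starting at $t$, repeatedly move to the node by which the current node was reached. This gives a simple path from $s$ to $t$ along which $\tau$ strictly increases. A path through the hub has length at least $D+X$. So our path consists of the two tails and a path in the core from $x_1$ to $x_{h+1}$.

Define the \emph{lag} of a core node $v$ on the path as $\tau(v)$ minus the depth of $v$. The lag never decreases along the path, and it grows by at least $2$ on each backward edge. It is at least $X$ at $x_1$ and less than $2X$ at $x_{h+1}$. In particular, no cable is traversed backwards.

The path therefore uses exactly one cable in each stage. Say that in stage $i$ this cable leaves the splitter of terminal $(i,z'_i,y'_i)$. Then $z'_1=z_1$ and $z'_{i+1}=z'_i+\phi_i(\bar y'_i)$, where $z'_{h+1}=z_{h+1}$. Lemma~\ref{lem:convex} gives $y'_i=y_i$, and hence $z'_i=z_i$, for all $i$. Apart from its cables, a splitter meets the rest of the core only in its root. So in each stage $i$, the path runs from $x_i$ to some leaf $w$ of its splitter, then along the cable, and then inside merger $(i,z_{i+1})$ from input $(y_i,w)$ to $x_{i+1}$.

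In the splitter, all nodes of the path are reached by time $t_i$, because their lag is below $2X$. The path enters each output leading to $w$ from a middle node of its fork. If that output is not prompt, it is reached at least three rounds after the root of the fork. So the lag grows by at least $\late_i(w)$ in the splitter.

In the merger, traversing a wire backwards increases the lag by at least $2q$. If the path does not do this, it uses exactly one wire of each tier. These wires lead from position $y_i$ to position $y_{i+1}$, so by Lemma~\ref{lem:convex} their directions are $c_0,\dots,c_q$. Thus, for $r\in[q]$ and $j=q-r+1$, the path crosses the junction containing the switch $\sigma_{\cL,i}(w_1\cdots w_{j-1})$ from in-port $(c_{r-1},w_j)$ to out-port $c_r$. If the switch differs from $w_j$, these ports are not adjacent and the crossing needs a backward edge.

Altogether, stage $i$ increases the lag by at least $\min\{2q,\late_i(w)+\miss_i(w)\}$. This exceeds $q/20$ for an expensive stage. The total increase is then more than $hq/80\ge X$, a contradiction.
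\end{proof}

\begin{lemma}\label{lem:cheap}
Uniformly for $i\le h/2$, stage $i$ is cheap with probability $o(1)$.
\end{lemma}
\begin{proof}
Condition on all switches outside stage $i$. We define a transcript $\Pi$. For each round up to $t_i$ and each port of a junction of stage $i$, it records whether none, one, or several of the port's neighbors \emph{within the junction} transmit. If exactly one does, it also records which. We make three observations.

\smallskip
\emph{The function $\late_i$ is determined by $\cL$ and $\Pi$.} Given $\cL$, the only unknown edges are those inside the junctions of stage $i$, and $\Pi$ describes their effect. So the first $t_i$ rounds can be simulated one after another, including who receives from whom.

\smallskip
\emph{The transcript depends on the switches but not on $\cL$.} Let $F$ consist of the tail nodes and the core nodes of depth $0$ or $D_0$. Changing $\cL$ changes only edges inside $F$. By induction on $j$, a node at distance at least $j$ from $F$ has the same history in the first $j$ rounds for all lines. The ports of stage $i$ have depths between $t_i$ and $D_0/2$, and a path between core nodes through the hub is longer than $D_0$. So these ports are at distance at least $t_i$ from $F$.

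\smallskip
\emph{The transcript says little about a typical line.} Let $\nu$ be the number of junctions in stage $i$. Each has $4\Delta$ ports, so the entropy of $\Pi$ satisfies $H(\Pi)\le 4\nu\Delta D\log(3\Delta+2)$. The lines partition the $\nu\Delta^2$ switches of the stage, so there are at least $2\nu\Delta^2/3^q$ lines. The vectors $\sigma_{L,i}$ of the different lines $L$ are independent, and hence the mutual informations satisfy $\sum_L I(\sigma_{L,i};\Pi)\le H(\Pi)$. Their average is therefore at most
\[
\frac{2\cdot3^qD\log(3\Delta+2)}{\Delta}=\frac{2\log(3\Delta+2)}{\sqrt\Delta}=o(1).
\]

By the last two observations, Pinsker's inequality and Jensen's inequality, the law of $(\cL,\Pi,\sigma_{\cL,i})$ is within total variation distance $o(1)$ of the law in which $\sigma_{\cL,i}$ is uniform and independent of $(\cL,\Pi)$. Under the latter law, each $\miss_i(w)$ is binomial with parameters $q$ and $2/3$. By the first observation, it is independent of $\late_i$. Using~\eqref{eq:late},
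\[
\E\sum_w 8^{-\late_i(w)-\miss_i(w)}\le\Big(\frac{17}8\Big)^q\Big(\frac13+\frac23\cdot\frac18\Big)^q=\Big(\frac{85}{96}\Big)^q .
\]
In a cheap stage the sum is at least $8^{-q/20}$. By Markov's inequality, this has probability at most $(8^{1/20}\cdot85/96)^q\le0.99^q=o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By Lemma~\ref{lem:cheap} and Markov's inequality, with probability $1-o(1)$ at least half of the first $h/2$ stages are expensive. Lemma~\ref{lem:lag} then gives $\tau(t)\ge D+X$. This holds for every choice of the coins and the message. By averaging, there is a fixed network on which $\tau(t)\ge D+X$ with probability $1-o(1)$ over the coins and a uniformly random message. Since $X=\Omega(\sqrt{D\log n})$, this proves the first claim and the bound for atomic messages.

Finally, let the message consist of $m\ge2n^2$ random bits, with no restriction on how it is conveyed. Fix the coins. There are at most $2^{n^2}$ patterns of who transmits in which of the first $D+X-1\le n$ rounds. As long as a node is not reached, it receives packets only from nodes that were not reached earlier. By induction on time, its history is determined by the pattern. So there are at most $2^{n^2}$ messages that $t$ can output correctly by round $D+X-1$ without being reached. The algorithm thus succeeds by that round with probability at most $o(1)+2^{n^2-m}=o(1)$.
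\end{proof}

\end{document}
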